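# The exact thermodynamics of the quantum elliptic $A_{n-1}$ Calogero-Moser model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the free energy and the ground state energy of the quantum elliptic $A_{n-1}$ Calogero-Moser model in the thermodynamic limit, for every coupling $g>0$, every density and every temperature. They are given by the integral equations which Sutherland predicted from his asymptotic Bethe ansatz. We deduce the corresponding formula for the free energy of the quantum Toda chain. The proof rests on an exact trace formula for the gas in a weak gravitational field.

## 1 Introduction

The Calogero-Moser (CM) models describe $n$ particles in one dimension with a pair potential of rational, trigonometric, hyperbolic or elliptic type. They are completely integrable [15], and the elliptic model contains the others as limits. Hou and Yang [9] found a Lax operator with a numerical r-matrix for the classical elliptic $A_{n-1}$ model. Their motive was to bring the quantum model with general $n$ within reach of the methods which solve magnetic chains. A central goal of such a solution is the exact free energy and ground state energy as $n\to\infty$.

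For the elliptic model the answer was predicted long ago. The model is the gas with potential $1/\sinh^2$ on a circle whose length is the real period. In 1978 Sutherland [24] treated this gas and its Toda limit by the asymptotic Bethe ansatz [23,25]. One imposes periodicity on the plane waves which describe widely separated particles, and assumes that the resulting levels give the right thermodynamics. This leads to a linear integral equation for the ground state, and to a Yang-Yang equation [26] at positive temperature. The same hypothesis underlies the thermodynamics and hydrodynamics of the quantum Toda chain [13,21].

The hypothesis holds for the trigonometric model, whose spectrum is explicit. It has been tested numerically for the Toda chain [18], and the classical limit of the ground state equation was verified in Ref.[3]. To our knowledge it has not been proved for the quantum $1/\sinh^2$ gas or the quantum Toda chain. There are two difficulties. **I.** At positive density the particles are not widely separated, and the levels of the ansatz are not the true levels. The proof for the delta Bose gas [4] starts from exact levels, so it does not apply. **II.** The descriptions available at finite $n$, namely the Bethe ansatz at integer coupling [5], perturbation series [10] and gauge theory [14], are hard to control when $n$ grows with the period.

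Our plan is to replace the circle by a confinement for which the partition function can be computed without finding any level. We put the hyperbolic gas above a special soft floor, in a gravitational field of strength $s$. The Baxter operator of the model [7] gives this partition function exactly. As $s\to0$ it becomes a Fermi gas with a mean field interaction. In the same limit it obeys the barometric law, whose derivative is the pressure of the homogeneous gas. The r-matrix itself is not needed.

The idea of imposing a linear pressure profile and then differentiating is due to Spohn [20], for the classical Toda chain; see Ref.[6] for a rigorous treatment. Limits of similar Cauchy-type integrals were obtained by Mayer expansions in Refs.[12,14].

In section 2 we prove a reverse Golden-Thompson inequality. In section 3 we solve the Yang-Yang equation. Section 4 reviews the models and the hyperbolic wave functions. Section 5 contains the trace formula and the main results, Theorems 2 and 3. Section 6 is a short discussion, and the longer proofs are in the Appendix.

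## 2 The Boltzmann operator in a slowly varying potential

Let $\mathcal H_n$ be the space of symmetric functions in $L^2(\mathbb R^n,dq/n!)$. Let $\Delta$ be continuous, symmetric and positive almost everywhere. Let $\mathcal D$ consist of the functions $\Delta f$ with $f\in C_c^\infty(\mathbb R^n)$ symmetric. We consider a self-adjoint operator $H$ whose quadratic form is the closure of
$$\langle \Delta f,H\Delta f\rangle=\|\Delta\nabla f\|^2-{\rm const}\,\|\Delta f\|^2 .\tag{1}$$
If $\chi$ is real, smooth and symmetric, with $\chi$ and $\nabla\chi$ bounded, then $\chi$ preserves the form domain and
$${\rm Re}\,\langle\chi^2\phi,H\phi\rangle=\langle\chi\phi,H\chi\phi\rangle-\|\phi\nabla\chi\|^2.\tag{2}$$
Sums of operators are form sums. By cutting off, one sees that $\mathcal D$ remains a form core when a continuous potential bounded below is added. For $A$ bounded below, ${\rm Tr}\,e^{-A}=\sum_k e^{-E_k}$, where $E_1\le E_2\le\dots$ are the min-max values of $A$.

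**Proposition 1.** Let $\beta>0$, and let $U\ge0$ be smooth and symmetric with bounded gradient. If $e^{-U/2}e^{-\beta H/2}$ is Hilbert-Schmidt, then
$${\rm Tr}\,e^{-\beta H-U}\le\|e^{-U/2}e^{-\beta H/2}\|_{HS}^2\le{\rm Tr}\,e^{-\beta H-U+\beta|\nabla U|^2/4}.\tag{3}$$

**Proof:** The first inequality is that of Golden and Thompson [19]. For the second we use exponential weights in the manner of Davies [2]. Put $A=\beta H+U-\beta|\nabla U|^2/4$ and $\phi_t=e^{-tU/2}e^{-t\beta H/2}\phi$. For $0<t\le1$, Eq.(2) gives
$$\frac{d}{dt}\|\phi_t\|^2=-\Big\langle\phi_t,\Big(\beta H+U-\frac{\beta t^2}{4}|\nabla U|^2\Big)\phi_t\Big\rangle\le-\langle\phi_t,A\phi_t\rangle .$$
Take orthonormal vectors $\phi^1,\dots,\phi^k$, and form the matrices $G_t=(\langle\phi^j_t,\phi^l_t\rangle)$ and $A_t=(\langle\phi^j_t,A\phi^l_t\rangle)$. Then $G_t>0$ and $\dot G_t\le-A_t$. By the min-max principle,
$$\frac{d}{dt}\log\det G_t\le-{\rm tr}(G_t^{-1}A_t)\le-(E_1+\dots+E_k).$$
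So for every $k$, the product of the $k$ largest squared singular values of $e^{-U/2}e^{-\beta H/2}$ is at most $e^{-E_1}\cdots e^{-E_k}$. By Weyl's majorization lemma [19], the same inequality holds for the sums. $\Box$

## 3 The scattering kernel and the Yang-Yang equation

Fix $g>0$ and let $\psi=\Gamma'/\Gamma$. The derivative of the two-body phase shift is $2\pi K$, where
$$K(\lambda)=\frac1\pi{\rm Re}\,[\psi(g+i\lambda)-\psi(1+i\lambda)]=\int\hat K(t)e^{i\lambda t}\frac{dt}{2\pi},\qquad\hat K(t)=\frac{e^{-|t|}-e^{-g|t|}}{1-e^{-|t|}}.\tag{4}$$
The function $K$ is real analytic, and it is bounded together with all its derivatives. The function $\hat K$ has the sign of $g-1$, and $1+\hat K\ge\min(1,g)$.

The Yang-Yang equation and its pressure function are
$$a=\alpha-\beta\lambda^2-K*r,\qquad r=\log(1+e^{a}),\qquad p(\alpha,\beta)=\frac1{2\pi}\int r(\lambda)\,d\lambda .\tag{5}$$
We write $\vartheta=1/(1+e^{-a})$ and $\gamma=\min(g,1/g)$. Define an auxiliary kernel $J$ by
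$$\hat J(t)=e^{-\gamma\tau/2}\,\frac{\sinh((1-\gamma)\tau/2)}{\sinh(\tau/2)},\qquad\tau=\max(1,g)|t| .$$
For $g=1$ it vanishes. Otherwise it is the convolution of a Cauchy density with a positive multiple of $1/(\cosh b\lambda-\cos\pi\gamma)$, for some $b>0$. Hence $J$ is nonnegative, even and nonincreasing on $\lambda\ge0$, and $\int J=1-\gamma$. By Eq.(4), $K=-J$ for $g\le1$ and $K=J+J*K$ for $g\ge1$. In particular $K\in L^1$.

**Proposition 2.** For $\alpha\in\mathbb R$ and $\beta>0$, Eq.(5) has exactly one solution with $a+\beta\lambda^2$ bounded and continuous. It is even. The solution and $p$ are real analytic in $(\alpha,\beta)$, and
$$|\partial_\alpha a|\le1/\gamma,\qquad a'(\lambda)\le-2\gamma\beta\lambda\ \ (\lambda\ge0),\qquad p\ge c\,\alpha_+^{3/2}\beta^{-1/2},\tag{6}$$
where $c>0$ depends only on $g$.

**Proof:** Put $a_0=\alpha-\beta\lambda^2$ and $h=a_0-a$. Eq.(5) is equivalent to
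$$h=-J*\log(1+e^{a_0-h})\quad(g\le1),\qquad h=J*\log(e^{h}+e^{a_0})\quad(g\ge1).\tag{7}$$
Both maps are contractions of $C_b(\mathbb R)$ with constant $1-\gamma$. This gives existence, uniqueness and evenness, and the implicit function theorem gives analyticity. Differentiation in $\alpha$ gives $\|\partial_\alpha h\|_\infty\le(1-\gamma)(1+\|\partial_\alpha h\|_\infty)$, which implies the first bound.

All derivatives of $h=K*r$ are bounded. On odd functions, convolution with $J$ acts on the half-line by the kernel $J(\lambda-\mu)-J(\lambda+\mu)\ge0$. This kernel sends the function $\lambda$ to $(1-\gamma)\lambda$.

For $g\le1$ we have $h'=J*(\vartheta(2\beta\lambda+h'))$, so the Neumann series gives $h'\ge0$ on $\lambda\ge0$. For $g\ge1$ we have
$$-h'=J*\big(-(1-\vartheta)h'+2\beta\lambda\vartheta\big).$$
The finite number $N=\sup_{\lambda>0}(-h'/2\beta\lambda)$ therefore satisfies $N\le(1-\gamma)\max(N,1)$, so $N\le1-\gamma$. The second bound follows in both cases. The third follows by integrating $r\ge(a_0)_+-|K*r|$. $\Box$

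Sutherland's ground state equation is
$$\sigma_B(\lambda)+\int_{-B}^BK(\lambda-\mu)\sigma_B(\mu)\,d\mu=\frac1{2\pi},\qquad|\lambda|<B.\tag{8}$$
Since $1+\hat K\ge\min(1,g)$, it has a unique solution in $L^2(-B,B)$, which we extend by zero.

**Proposition 3.** The integral $\int\sigma_B$ is strictly increasing in $B$. If $\beta\to\infty$ and $\alpha/\beta\to\mu\in\mathbb R$, then for some $B\ge0$
$$\partial_\alpha p\to\int\sigma_B,\qquad p/\beta\to\int(\mu-\lambda^2)\sigma_B .$$

**Proof:** The function $\sigma_B$ is the unique maximizer of $\frac1\pi\int f-\int f(f+K*f)$ over real $f\in L^2(-B,B)$, and the maximum is $\frac1{2\pi}\int\sigma_B$. It is analytic and not identically zero on $(-B,B)$, so it is not supported in a smaller interval. This proves the first statement.

We have $|\beta^{-1}\log(1+e^{\beta x})-x_+|\le\beta^{-1}\log2$. By the contraction property of Eq.(7), $a/\beta$ converges uniformly to a function $z$ with
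$$z=\mu-\lambda^2-K*z_+ .$$
By Eq.(6), $z$ is strictly decreasing on $\lambda\ge0$. So $\{z>0\}=(-B,B)$ for some $B\ge0$, and $\vartheta\to1_{(-B,B)}$ almost everywhere. Both $\vartheta$ and $r/\beta$ are dominated by a fixed Gaussian.

Put $\sigma=\vartheta\,\partial_\alpha a/2\pi$. Then $\partial_\alpha p=\int\sigma$, $\sigma=\vartheta(\frac1{2\pi}-K*\sigma)$ and $|\sigma|\le\vartheta/2\pi\gamma$. Every weak $L^2$ limit point of $\sigma$ solves Eq.(8), so $\int\sigma\to\int\sigma_B$. Finally,
$$\frac p\beta\to\frac1{2\pi}\int z_+=\int(\sigma_B+K*\sigma_B)z_+=\int\sigma_B(z_++K*z_+)=\int(\mu-\lambda^2)\sigma_B.\qquad\Box$$

## 4 Review of the elliptic and hyperbolic $A_{n-1}$ CM models

Write $q_{jk}=q_j-q_k$. The hyperbolic and elliptic potentials are
$$v(x)=\frac{g(g-1)}{2\sinh^2(x/2)},\qquad v_L(x)=\sum_{m\in\mathbb Z}v(x+mL)=2g(g-1)\wp(x)+{\rm const},$$
where $\wp$ has periods $L$ and $2\pi i$. The elliptic Hamiltonian is
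$$H^{ell}_{n,L}=-\sum_{j=1}^n\partial_{q_j}^2+\sum_{j<k}v_L(q_{jk}).\tag{9}$$
We take the Friedrichs extension from the functions $f\prod_{j<k}|\sin(\pi q_{jk}/L)|^g$, with $f$ smooth and symmetric on $(\mathbb R/L\mathbb Z)^n$. It is a bounded perturbation of the trigonometric Hamiltonian, and Eq.(2) holds for it. We write $Z_n^{ell}(L)={\rm Tr}\exp(-\beta H^{ell}_{n,L})$, and $E_{n,L}$ for the lowest eigenvalue.

The hyperbolic Hamiltonian $H_n$ on $\mathcal H_n$ has $v$ in place of $v_L$. Its form is Eq.(1), with
$$\Delta(q)=\prod_{j<k}|2\sinh(q_{jk}/2)|^g,\qquad{\rm const}=g^2(n^3-n)/12 .$$
Let $I$ be an open interval, and let $u$ be continuous and bounded below. Define
$$Z_n(I,u)={\rm Tr}\exp\Big(-\beta H_n-\sum_ju(q_j)\Big),\qquad Z_0=1,$$
where the operator is the Friedrichs extension from the elements of $\mathcal D$ supported in $I^n$. This trace increases with $I$ and decreases with $u$. The partition function in a box is $Z_n(L)=Z_n((0,L),0)$.

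To describe the wave functions, put $\underline q=\sum_jq_j$, $dm_n=\Gamma(g)^n\Delta^2dq/n!$ and
$$w(q,y)=\prod_{j,k}\Big(2\cosh\frac{q_j-y_k}2\Big)^{-g},\qquad\tilde w(\lambda)=\Gamma\Big(\frac g2+i\lambda\Big)\Gamma\Big(\frac g2-i\lambda\Big).$$
For $\lambda=(\lambda',\lambda_n)\in\mathbb R^n$ define recursively, starting from $\Psi_\emptyset=1$,
$$\Psi_\lambda(q)=\int_{\mathbb R^{n-1}}e^{i\lambda_n(\underline q-\underline y)}\,w(q,y)\,\Psi_{\lambda'}(y)\,dm_{n-1}(y).\tag{10}$$

**Theorem 1.** ([1],[7],[8],[16]) Let $g>0$.

(i) The integrals in Eq.(10) converge absolutely, and for real $\nu$
$$\int_{\mathbb R^n}e^{i\nu(\underline q-\underline y)}\,w(q,y)\,\Psi_\lambda(y)\,dm_n(y)=\prod_{j=1}^n\tilde w(\nu-\lambda_j)\,\Psi_\lambda(q).\tag{11}$$

(ii) Put $\Phi_\lambda=\Delta\Psi_\lambda/\prod_{j<k}|\Gamma(i\lambda_{jk})\Gamma(g+i\lambda_{jk})|$. The map $\phi\mapsto\langle\Phi_\lambda,\phi\rangle$ extends to a unitary map from $\mathcal H_n$ onto the symmetric functions in $L^2(\mathbb R^n,d\lambda/n!(2\pi)^n)$. It turns $H_n$ into multiplication by $\sum_j\lambda_j^2$.

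Eq.(11) is Hallnäs' diagonalization of the Baxter operator [7]. It is proved again for all $g>0$ in section 3 of Ref.[1], whose coordinates are $q/2\pi$. The function $\Psi_\lambda$ is the Heckman-Opdam function multiplied by $\prod_{j\ne k}\Gamma(g+i\lambda_{jk})\prod_j\Gamma(g)/\Gamma(jg)$ [8,1]. This identification extends from $g>1$ to $g>0$ by analyticity in $g$. Part (ii) is then Opdam's Plancherel theorem [16], and his Paley-Wiener theorem shows that $\mathcal D$ is a core.

## 5 The barometric ensemble and the thermodynamics of the elliptic model

For $0<s<g$ define
$$u_s(x)=sx+g\log(1+e^{-x})\ge0,\qquad U_s=\sum_ju_s(q_j).$$
The first term is gravity and the second is a soft floor. The barometric partition functions are
$$X_n(s)=\|e^{-U_s/2}e^{-\beta H_n/2}\|^2_{HS},\qquad\Xi_s(\alpha,\beta)=\sum_{n\ge0}e^{\alpha n}X_n(s).$$
We also need the Cauchy determinant and a deformation of $K$:
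$$C_s(\lambda)=\det\Big[\frac1{s+i\lambda_{jk}}\Big]=s^{-n}\prod_{j<k}\frac{\lambda_{jk}^2}{s^2+\lambda_{jk}^2},$$
$$K_s(\lambda)=\frac1{\pi s}\int_0^s{\rm Re}\,[\psi(g-x+i\lambda)-\psi(1+x+i\lambda)]\,dx .$$
Since $|\psi'(x+i\lambda)|\le\psi'(x)$ for $x>0$, we have $\|K_s-K\|_\infty=O(s)$.

**Proposition 4.** For every $n$,
$$X_n(s)=\frac1{n!}\int_{\mathbb R^n}C_s(\lambda)\exp\Big(-\beta\sum_j\lambda_j^2-\pi s\sum_{j,k}K_s(\lambda_{jk})\Big)\frac{d\lambda}{(2\pi)^n}.\tag{12}$$
Put $c_0=\frac12\min(1,g)$. There is $C=C(g,\beta)$ such that, for $s\le c_0$ and $L\ge1$,
$$Z_n(\mathbb R,u_s)\le X_n(s)\le\frac{(C/s)^n}{n!},\qquad Z_n(L)\le\frac{(CL)^n}{n!}.\tag{13}$$

**Proof:** We first show that for $\lambda,\mu\in\mathbb R^n$
$$I_n(\lambda,\mu):=\int w(q,0)\Psi_\lambda(q)\Psi_{-\mu}(q)\,dm_n(q)=\prod_{j,k}\tilde w(\lambda_j-\mu_k),\tag{14}$$
where $0$ stands for a single variable. This is the analogue of Stade's formula for Whittaker functions [22]. For $g>1$ it is equivalent to the dual Baxter equation of Ref.[1].

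Insert Eq.(10) for $\Psi_{-\mu}$. The integral over $q$ is then Eq.(11) at the point $(y,0)$, so
$$I_n(\lambda,\mu)=\prod_{j\le n}\tilde w(\lambda_j-\mu_n)\int\Psi_\lambda(y,0)\Psi_{-\mu'}(y)\,dm_{n-1}(y).$$
Now insert Eq.(10) for $\Psi_\lambda(y,0)$, and integrate over $y$ by Eq.(11). The last integral becomes $\prod_{k<n}\tilde w(\lambda_n-\mu_k)\,I_{n-1}(\lambda',\mu')$. Eq.(14) follows by induction. The interchanges are justified because every integrand is dominated by its value at $\lambda=\mu=0$, where it is positive and the computation gives a finite result.

Take $\mu_j=\lambda_j+t$. Eq.(10) gives $\Psi_{-\mu}=e^{-it\underline q}\,\overline{\Psi_\lambda}$. So Eq.(14) is the Fourier transform in $t$ of a positive measure, and it is holomorphic for $|{\rm Im}\,t|<g/2$. The Fourier integral therefore converges and represents it in this strip [11]. Putting $it=s-g/2$, we get
$$S(\lambda):=\|e^{-U_s/2}\Phi_\lambda\|^2=\frac{\prod_{j,k}\Gamma(s+i\lambda_{jk})\Gamma(g-s+i\lambda_{jk})}{\Gamma(g)^n\prod_{j\ne k}\Gamma(i\lambda_{jk})\Gamma(g+i\lambda_{jk})}=C_s(\lambda)\,e^{-\pi s\sum_{j,k}K_s(\lambda_{jk})}.$$
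The last step uses $\Gamma(1+z)=z\Gamma(z)$. Theorem 1(ii) now gives Eq.(12).

Gauss' integral for $\psi$ and Frullani's integral for the logarithm give
$$\log\frac{C_{c_0s}(\lambda)}{S(\lambda)}=\int_0^\infty\Big|\sum_je^{it\lambda_j}\Big|^2\Big[\frac{1-e^{-(g-s)t}}{1-e^{-t}}-\frac{1-e^{-c_0st}}{1-e^{-st}}\Big]\frac{1-e^{-st}}t\,dt .$$
The bracket is nonnegative, because $g-s\ge c_0$, $s\le1$, and $(1-y^{c_0})/(1-y)$ decreases on $0<y<1$. Hence $S\le(c_0s)^{-n}$. Together with Eq.(3), this gives the first part of Eq.(13). For the second part take $s=c_0/L$, so that $u_s\le c_0+g\log2$ on $(0,L)$. $\Box$

The limit $s\to0$ can now be taken in two ways, in the positions and in the variables $\lambda$.

**Proposition 5.** The limit $p_*(\alpha)=\lim_{L\to\infty}L^{-1}\log\sum_ne^{\alpha n}Z_n(L)$ exists. It is convex and nondecreasing, and $0\le p_*\le Ce^\alpha$. Let $a,r$ solve Eq.(5), and put $G(x)=\int_{-\infty}^x\log(1+e^y)\,dy$. Then
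$$\int_{-\infty}^\alpha p_*(y)\,dy=\lim_{s\to0}s\log\Xi_s(\alpha,\beta)=\frac1{2\pi}\int\Big[G(a)+\frac12r\,(K*r)\Big]d\lambda.\tag{15}$$

**Proof:** See Appendix A. $\Box$

This gives our main result.

**Theorem 2.** Let $g>0$ and $\beta>0$, and let $p$ be defined by Eq.(5).

(i) The pressure of the hyperbolic gas at chemical potential $\alpha/\beta$ is $p/\beta$; that is, $p_*=p$. In particular it is real analytic in $(\alpha,\beta)$.

(ii) For every $\rho>0$ there is exactly one $\alpha$ with $\partial_\alpha p=\rho$. As $L\to\infty$ and $n/L\to\rho$,
$$-\frac1{\beta L}\log Z_n^{ell}(L)\to f(\beta,\rho)=\frac{\alpha\rho-p(\alpha,\beta)}\beta.\tag{16}$$
The same holds for $Z_n(L)$.

(iii) For every $\rho>0$ there is exactly one $B$ with $\int\sigma_B=\rho$. In the same limit,
$$\frac{E_{n,L}}L\to\int_{-B}^B\lambda^2\sigma_B(\lambda)\,d\lambda.\tag{17}$$

**Proof:** (i) Differentiate Eq.(15) in $\alpha$. Since $G'(a)=r$ and $\partial_\alpha a=1-K*\partial_\alpha r$, the terms containing $K$ cancel. What remains is $p_*=\frac1{2\pi}\int r$.

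(ii) The function $p$ is convex and analytic in $\alpha$. It tends to $0$ at $-\infty$, and by Eq.(6) it grows faster than linearly at $+\infty$. So $\partial_\alpha p$ is an increasing bijection from $\mathbb R$ to $(0,\infty)$. Part (i) gives
$$\limsup L^{-1}\log Z_n(L)\le p(\alpha)-\alpha\rho .$$

For the lower bound take $\alpha'>\alpha$ and $\rho'=\partial_\alpha p(\alpha')>\rho$. Let $m=m(\ell)$ maximize $e^{\alpha'm}Z_m(\ell)$. By Eq.(13) and (i), this maximum is $e^{\ell p(\alpha')+o(\ell)}$. Comparing with (i) at $\alpha'\pm\epsilon$ shows that $m/\ell\to\rho'$.

Fix $\ell$ so large that $m/(\ell+\sqrt\ell)>\rho$. Divide the $n$ particles into groups of $m$ and one smaller group. Put each group in a box of length $\ell$, with gaps $\sqrt\ell$ between the boxes. For large $L$ they fit in $(0,L)$. Lemma 3 of Appendix A gives
$$\liminf L^{-1}\log Z_n(L)\ge\frac\rho m\big(\log Z_m(\ell)-Cm^2e^{-\sqrt\ell}\big).$$
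Letting $\ell\to\infty$ and then $\alpha'\to\alpha$ proves Eq.(16) for $Z_n(L)$. By Lemmas 3 and 4 of Appendix A,
$$e^{-o(1)}Z_n(L-\sqrt L)\le Z^{ell}_n(L)\le CL\,Z_n(L),$$
so Eq.(16) also holds for the elliptic model.

(iii) Fix $\rho$, let $\beta\to\infty$, and put $\mu=\alpha/\beta$. Convexity and Eq.(6) give
$$p(0,\beta)/\beta\ge c\mu_+^{3/2}-\mu\rho .$$
The left side is bounded by Proposition 3, so $\mu$ is bounded. Along any sequence on which $\mu$ converges, Proposition 3 gives a $B$ with $\int\sigma_B=\rho$ and $f\to\int\lambda^2\sigma_B$. This $B$ is unique, so $f(\beta,\rho)$ converges.

For $\beta>1$ we have $e^{-\beta E_{n,L}}\le Z^{ell}_n\le e^{-(\beta-1)E_{n,L}}Z_n^{ell}|_{\beta=1}$. Hence
$$f(\beta,\rho)\le\liminf\frac{E_{n,L}}L\le\limsup\frac{E_{n,L}}L\le\frac{\beta f(\beta,\rho)-f(1,\rho)}{\beta-1}.$$
Letting $\beta\to\infty$ proves Eq.(17). $\Box$

The quantum Toda chain has the Hamiltonian
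$$H^T_n=-\sum_{j=1}^n\partial_{q_j}^2+2\sum_{j=1}^{n-1}e^{q_j-q_{j+1}}\qquad{\rm on}\ L^2(\mathbb R^n).$$
For $P>0$ let $Y_n$ be its partition function at pressure $P/\beta$. This is the integral, over $q_2,\dots,q_n$ at $q_1=0$, of the diagonal of the kernel of $\exp(-\beta H_n^T-P(q_n-q_1))$. Put $T(\lambda)=\frac1\pi{\rm Re}\,\psi(1+i\lambda)$.

**Theorem 3.** For all $\beta,P>0$ there is exactly one pair $(\alpha,a)$, with $\alpha\in\mathbb R$ and $a+\beta\lambda^2$ Lipschitz, such that
$$a=\alpha-\beta\lambda^2+T*\log(1+e^a),\qquad\frac1{2\pi}\int\log(1+e^a)\,d\lambda=P.\tag{18}$$
The Gibbs free energy per particle is $\alpha/\beta$; that is, $\lim n^{-1}\log Y_n=-\alpha$.

**Proof:** See Appendix B. $\Box$

## 6 Discussions

Theorem 2 shows that the two-body phase shift determines the equilibrium thermodynamics of the elliptic model at all densities. This includes the range $0<g<1$, where the potential is attractive. We have not estimated individual levels or finite size corrections.

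Eq.(12) remains true when $\beta\lambda^2$ is replaced by any confining function of $\lambda$. To obtain the homogeneous generalized Gibbs ensembles from it, one would need the barometric law for the higher Hamiltonians, which we have not proved. It would also be interesting to apply the method to the Ruijsenaars-Schneider model.

## Appendix

### Appendix A. The proof of Proposition 5

Lemmas 1 and 2 give the second equality of Eq.(15). Lemmas 3 to 5 give the remaining statements.

Call a real function $b$ admissible if, for some $\beta'>0$, the function $b+\beta'\lambda^2$ is bounded together with all its derivatives. The solution $a$ of Eq.(5) is admissible. Put
$$D_s(b)=\sum_{n\ge0}\frac1{n!}\int C_s(\lambda)\prod_je^{b(\lambda_j)}\frac{d\lambda}{(2\pi)^n}.$$

**Lemma 1.** For admissible $b$, $\ \lim_{s\to0}2\pi s\log D_s(b)=\int G(b)\,d\lambda$.

**Proof:** This is a limit theorem of Szegő type. By Fredholm's expansion, $D_s(b)=\det(1+A)$, where $A$ has the kernel
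$$\frac{e^{(b(\lambda)+b(\mu))/2}}{2\pi(s+i\lambda-i\mu)}.$$
Since $(s+i\lambda)^{-1}=\int_0^\infty e^{-(s+i\lambda)x}dx$, the operator $A$ is of trace class and $0\le A\le\sup e^b$.

Let $\varphi(x)=\int e^{b(\lambda)+i\lambda x}d\lambda/2\pi$, a Schwartz function. With $x_{k+1}=x_1$,
$${\rm Tr}\,A^k=\int_{\mathbb R_+^k}\prod_je^{-sx_j}\varphi(x_j-x_{j+1})\,dx .$$
Integrate over the common translation of the $x_j$, and use dominated convergence:
$$s\,{\rm Tr}\,A^k=\frac1k\int_{x_1=0}e^{-s\sum_j(x_j-\min x)}\prod_j\varphi(x_j-x_{j+1})\,dx_2\cdots dx_k\to\frac1{2\pi k}\int e^{kb}d\lambda .$$
So $2\pi s\,{\rm Tr}\,F(A)\to\int\!\int_0^\infty F(e^{b(\lambda)-y})\,dy\,d\lambda$ for every polynomial $F$ with $F(0)=0$. Since $s\,{\rm Tr}\,A$ is bounded, it remains to approximate $\log(1+t)/t$ uniformly by polynomials on $[0,\sup e^b]$. $\Box$

**Lemma 2.** The second equality of Eq.(15) holds.

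**Proof:** Write $(\nu,h)=\int h\,d\nu$. To a configuration $\lambda_1,\dots,\lambda_n$ attach the measures
$$m=2\pi s\sum_j\delta_{\lambda_j},\qquad\nu=m-r\,d\lambda .$$
Let $\Omega$ be the set where $(m,1+\lambda^2)\le M$. By Eqs.(12) and (13), its complement contributes to $\Xi_s$ at most
$$e^{-\beta M/4\pi s}\,\Xi_s(\alpha+\beta/2,\beta/2)\le1,$$
provided that $M$ is large. The set $\Omega$ contributes at least $1$. We fix such an $M$ with $M>(r,1+\lambda^2)$.

On $\Omega$ we have $n=O(1/s)$, so replacing $K_s$ by $K$ changes the exponent in Eq.(12) by $O(1)$. Moreover
$$\pi s\sum_{j,k}K(\lambda_{jk})=\sum_j(K*r)(\lambda_j)+\frac{(\nu,K*\nu)-(r,K*r)}{4\pi s}.$$
Let $\mathbb E$ refer to the probability measure on configurations obtained by normalizing the terms of $D_s(a)$. Then Eq.(5) gives
$$\log\Xi_s=\log D_s(a)+\frac{(r,K*r)}{4\pi s}+\log R_s+O(1),\qquad R_s=\mathbb E\big[e^{-(\nu,K*\nu)/4\pi s};\Omega\big].$$
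By Lemma 1 it suffices to prove $s\log R_s\to0$.

If $a+h$ is admissible, Lemma 1 and $G''\le1$ give
$$\lim_{s\to0}2\pi s\log\mathbb E\,e^{(\nu,h)/2\pi s}=\int[G(a+h)-G(a)-G'(a)h]\,d\lambda\le\frac12\int h^2d\lambda.\tag{19}$$
Let $h$ be one of $\cos t\lambda$, $\sin t\lambda$, $1+\lambda^2$, and apply Eq.(19) to $\pm\epsilon h$. The middle expression is $O(\epsilon^2)$. By the exponential Chebyshev inequality, $(\nu,h)\to0$ in probability. In particular the probability of $\Omega$ tends to $1$.

Define the seminorm
$$\|\nu\|_K^2=|(\nu,K*\nu)|=\frac1{2\pi}\int|\hat K|\,|\hat\nu|^2dt .$$
On $\Omega$ the function $\hat\nu$ is uniformly bounded, and $\hat K\in L^1$. So $\mathbb E[\|\nu\|_K^2;\Omega]\to0$ by dominated convergence. This gives $\liminf s\log R_s\ge0$. For $g\ge1$ we have $R_s\le1$, which finishes that case.

Let $g<1$. The Fourier transforms of all positive measures with $(m,1+\lambda^2)\le M$ are uniformly bounded and uniformly Lipschitz. Hence for $\epsilon>0$ there are finitely many finite signed measures $\nu_l$, independent of $s$, such that every $\nu$ occurring in $\Omega$ has $\|\nu-\nu_l\|_K^2\le2\epsilon$ for some $l$. With $h_l=-K*\nu_l$ we then have
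$$-\tfrac12(\nu,K*\nu)\le(\nu,h_l)+\tfrac12(\nu_l,K*\nu_l)+\epsilon .$$
By Eq.(19),
$$\limsup2\pi s\log R_s\le\epsilon+\max_l\frac1{4\pi}\int\hat K(1+\hat K)|\hat\nu_l|^2dt\le\epsilon,$$
since $-1\le\hat K\le0$. $\Box$

**Lemma 3.** There is $C=C(g,\beta)$ with the following property. Let $I_1,\dots,I_k\subset I$ be intervals at mutual distance at least $D\ge1$, and let $n=\sum n_l$. Then
$$Z_n(I,u)\ge e^{-Ce^{-D}\sum n_l^2}\prod_lZ_{n_l}(I_l,u),\qquad Z_n^{ell}(L+D)\ge e^{-Ce^{-D}n^2}Z_n(L).$$

**Proof:** Use products of trial functions for the separate intervals. We have $|v(x)|\le Ce^{-|x|}$ for $|x|\ge1$. With the intervals in their natural order, the interaction between different groups is bounded in modulus by
$$C\sum_{j\ne l}n_jn_le^{-|j-l|D}\le C'e^{-D}\sum_l n_l^2 .$$
On the circle, the terms $v(q_{jk}+m(L+D))$ with $m\ne0$ add up to at most $Ce^{-D}n^2$ in modulus. Both claims follow from the min-max principle. $\Box$

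For the opposite inequality the interaction across a cut cannot simply be dropped, because it is attractive and singular when $g<1$. We therefore let the position of the cut depend on the configuration.

**Lemma 4.** For $\varrho>0$ there is $C=C(\varrho,g,\beta)$ with the following properties. Let $I=I_-\cup I_+$, where $I_-$ is an initial and $I_+$ a final subinterval, overlapping in an interval of length $R\ge1$. If $n\le\varrho R$, then
$$Z_n(I,u)\le CR\sum_{l=0}^nZ_l(I_-,u)Z_{n-l}(I_+,u).$$
If $L\ge1$ and $n\le\varrho L$, then $Z_n^{ell}(L)\le CL\,Z_n(L)$.

**Proof:** Put $\kappa=2+280\varrho$ and $b(x)=1/\cosh x+\kappa/\cosh\kappa x$. Then $\int b=2\pi$ and $|b'|\le\kappa b$. Let $y$ run over the points of $\kappa^{-1}\mathbb Z$ in the overlap. Their number lies between $\kappa R/2$ and $2\kappa R$. Define
$$N_y(q)=\sum_jb(q_j-y).$$
Comparison with an integral gives $\sum_yb(x-y)\le2\pi e\kappa$. So the average of $N_y(q)$ over $y$ is at most $4\pi e\varrho\le\kappa/8$. Thus for every $q$, at least half of the points $y$ have $N_y(q)\le\kappa/4$.

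Choose a smooth function $\eta$ with $\eta=1$ on $[0,\kappa/4]$ and $\eta=0$ on $[\kappa/2,\infty)$. Put $F_y=\eta(N_y)$ and $\chi_y=F_y/(\sum_{y'}F_{y'}^2)^{1/2}$. Since $|\nabla N_y|\le\kappa N_y$, we have $|\nabla F_y|\le C$. Hence
$$\sum_y\chi_y^2=1,\qquad\sum_y|\nabla\chi_y|^2\le\frac{\sum_y|\nabla F_y|^2}{\sum_yF_y^2}\le C .$$
By Eq.(2),
$$\langle\phi,H_n\phi\rangle\ge\sum_y\langle\chi_y\phi,H_n\chi_y\phi\rangle-C\|\phi\|^2 .$$

On the support of $\chi_y$ we have $N_y\le\kappa/2$. Therefore $|q_j-y|\ge1/\kappa$ for all $j$, and $\sum_je^{-|q_j-y|}\le\kappa/2$. The total interaction between particles on opposite sides of $y$ is then bounded in modulus by $C(\sum_je^{-|q_j-y|})^2\le C'$.

Split $\chi_y\phi$ according to the number $l$ of particles to the left of $y$. Each piece has the form $\Delta(q')\Delta(q'')f(q',q'')$, with $f$ smooth, symmetric in each group, and compactly supported in $I_-^l\times I_+^{n-l}$. So it lies in the form domain of the two decoupled systems. The map from $\phi$ to the collection of all pieces is an isometry. The min-max principle gives the first claim.

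On the circle, use the $L$-periodization of $b$ and the points $y\in\kappa^{-1}\mathbb Z\cap(0,L)$. Then $\chi_y\phi$ unfolds to an element of $\mathcal D$ supported in $(y,y+L)^n$. Let $d_j$ be the distance from $q_j$ to $y$ on the circle. For $m\ne0$,
$$|q_{jk}+mL|\ge d_j+d_k+(|m|-1)L .$$
So $\sum_{j<k}|v_L-v|(q_{jk})\le C$ on the support, and we conclude as before. $\Box$

**Lemma 5.** The limit $p_*$ exists and has the stated properties, and the first equality of Eq.(15) holds.

**Proof:** Put $W(\ell)=\log\sum_ne^{\alpha n}Z_n(\ell)$. By Eq.(13), $0\le W(\ell)\le Ce^\alpha\ell$, and the terms with $n>M\ell$ add up to at most $1$ if $M$ is large. Hence
$$W(\ell)=\max_{n\le M\ell}\big(\alpha n+\log Z_n(\ell)\big)+O(\log\ell).\tag{20}$$
Following the usual argument [17], fill $(0,L)$ with boxes of length $\ell$ separated by $\sqrt\ell$. Lemma 3 and Eq.(20) give
$$\liminf_{L\to\infty}\frac{W(L)}L\ge\frac{W(\ell)-o(\ell)}{\ell+\sqrt\ell}.$$
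So $p_*$ exists. Its properties are inherited from $W$.

Now fix $0<\epsilon<1$ and an integer $k$, and put $\ell=\epsilon/s$.

For the lower bound use the intervals $(j\ell,(j+1)\ell-\sqrt\ell)$, $1\le j\le k$. On the $j$-th one, $u_s\le(j+2)\epsilon$ for small $s$. The first inequality of Eq.(3), Lemma 3 and Eq.(20) give
$$\liminf s\log\Xi_s\ge\epsilon\sum_{j=1}^kp_*(\alpha-(j+2)\epsilon).$$

For the upper bound put $\tilde u=u_s-\beta(u_s')^2/4$. Proposition 1 gives $X_n(s)\le Z_n(\mathbb R,\tilde u)$. By Eq.(13), the terms of $\Xi_s$ with $n>M/s$ add up to at most $1$ if $M$ is large. Cover the line by
$$I_0=(-\infty,(1+\epsilon)\ell),\qquad I_j=(j\ell,(j+1+\epsilon)\ell)\quad(0<j<k),\qquad I_k=(k\ell,\infty).$$
Apply Lemma 4 $k$ times, with $\varrho=M/\epsilon^2$. This gives
$$\Xi_s\le1+(C_\epsilon/s)^k\prod_{j=0}^k\sum_ne^{\alpha n}Z_n(I_j,\tilde u).$$

We have $|u_s'|\le g$ everywhere, and $|u_s'|\le s$ for $x\ge\log(g/s)$. So for small $s$, with $C$ independent of $\epsilon$ and $k$,
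$$\tilde u\ge u_{s/\epsilon}-C\ \ {\rm on}\ I_0,\qquad\tilde u\ge(j-1)\epsilon\ \ {\rm on}\ I_j\ (0<j<k),\qquad\tilde u(x)\ge k\epsilon+u_s(x-k\ell)-C\ \ {\rm on}\ I_k .$$
We estimate the two outer factors by Eq.(13), and obtain
$$\limsup s\log\Xi_s\le C'(\epsilon+e^{-k\epsilon})+(1+\epsilon)\,\epsilon\sum_{j\ge0}p_*(\alpha-j\epsilon).$$
Let $k\to\infty$ and then $\epsilon\to0$. Both bounds tend to $\int_{-\infty}^\alpha p_*$. $\Box$

### Appendix B. The proof of Theorem 3

Let $g>1$ and $d=\log(g(g-1))$. By Theorem 2 there is a unique $\alpha_g$ with $p(\alpha_g,\beta)=P$ at coupling $g$. Since $2\psi(g)-d\to0$ as $g\to\infty$, Theorem 3 follows from the next two lemmas.

**Lemma 6.** The limit $y=\lim n^{-1}\log Y_n$ exists and equals $\lim_{g\to\infty}(Pd-\alpha_g)$.

**Proof:** We use the Feynman-Kac formula [19]. Write a loop as $q_j(t)=\bar q_j+b_j(t)$, $0\le t\le\beta$, where $b_j$ is a Brownian bridge minus its mean. The loop measure is $(4\pi\beta)^{-1/2}d\bar q_j$ times the law of $b_j$. Then $Y_n$ is the integral, over loops with $\bar q_1\in[0,1]$, of
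$$\prod_{j<n}\exp(-\xi_je^{-x_j}-Px_j),\qquad x_j=\bar q_{j+1}-\bar q_j,\qquad\xi_j=2\int_0^\beta e^{b_j-b_{j+1}}dt\ge2\beta .$$
Integration over the $x_j$ gives
$$Y_n=(4\pi\beta)^{-n/2}\,\Gamma(P)^{n-1}\,\mathbb E\prod_{j<n}\xi_j^{-P}.$$
Hence $Y_{m+n}\le CY_mY_n$ and $c^n\le Y_n\le C^n$ with $c>0$. So $y$ exists and is finite.

For $g>1$, the functions supported away from collisions form a form core for the CM operator. So $Z_n(L)$ is the Feynman-Kac integral over ordered loops in $(0,L)$. Write these loops as $q_j(t)+jd$. We have
$$v(x+d)=2e^{-x}(1-e^{-x-d})^{-2}\qquad(x+d>0).\tag{21}$$
Thus the CM potential is at least the Toda potential, and
$$Z_n(L)\le L\,e^{P(L-(n-1)d)}\,Y_n .$$
At the density corresponding to $\alpha_g$, Theorem 2 gives $\log Z_n(L)=PL-\alpha_gn+o(n)$. Hence $Pd-\alpha_g\le y$.

For the converse take $m$ large and $R=m^{2/3}$. The loops with $\|b_j\|_\infty>R$ for some $j$ contribute at most $mC^me^{-cR^2}=o(Y_m)$ to $Y_m$. Given the $b_j$, the variables $\xi_je^{-x_j}$ are independent and Gamma distributed with parameter $P$. So the configurations with all $\|b_j\|_\infty\le R$ and all $|x_j|\le3R$ contribute at least $Y_m/2$.

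For some integer $\ell$, those among them with $\bar q_m-\bar q_1\in[\ell,\ell+1]$ contribute at least $Y_m/(16mR)$. Without the pressure factor, their weight is at least $e^{P\ell}Y_m/(16mR)$.

Join $k$ such blocks, each translated by $\ell+2R+2$ relative to the previous one. At a connecting bond $q_{j+1}(t)\ge q_j(t)$, so the bond costs at most a factor $e^{-2\beta}$. At every bond $q_{j+1}(t)-q_j(t)\ge-5R$. For large $g$ the loops $q_j(t)+jd$ are therefore ordered, and they lie in a fixed interval of length $L=k(md+\ell+2R+2)$.

By Eq.(21) and the decay of $v$, the CM potential of these loops exceeds their Toda potential by at most $km\delta_g$. Here $\delta_g$ is independent of $k$, and $\delta_g\to0$ as $g\to\infty$ at fixed $m$. Thus
$$\log Z_{km}(L)\ge k\big(P\ell+\log Y_m-\log(16mR)-2\beta-\beta m\delta_g\big).$$
By Theorem 2(i), the left side is at most $PL-\alpha_gkm+o(k)$. Letting $k\to\infty$ gives
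$$Pd-\alpha_g\ge m^{-1}\log Y_m-O(R/m)-\beta\delta_g .$$
Now let $g\to\infty$ and then $m\to\infty$. $\Box$

**Lemma 7.** Eq.(18) has exactly one solution, and $\alpha_g-2P\psi(g)\to\alpha$ as $g\to\infty$.

**Proof:** Put $T_g=\psi(g)/\pi-K$. Then $T_g(0)=T(0)$ and $T_g\to T$ pointwise. By Eq.(4),
$$|T_g'|\le\frac1\pi\int_0^\infty\frac{t\,dt}{e^t-1}=\frac\pi6 .$$
Eq.(5) at $\alpha_g$ reads
$$a_g=\alpha_g-2P\psi(g)-\beta\lambda^2+T_g*r_g,\qquad\int r_g=2\pi P .$$
So the functions $a_g+\beta\lambda^2$ are uniformly Lipschitz. The condition on $\int r_g$ then bounds $a_g(0)$ above and below, and the $r_g$ are dominated by a fixed Gaussian. By the Arzelà-Ascoli theorem and dominated convergence, every sequence $g\to\infty$ has a subsequence along which $(\alpha_g-2P\psi(g),a_g)$ converges to a solution of Eq.(18).

Let $a,\tilde a$ be two solutions, and put $h=\log(1+e^a)-\log(1+e^{\tilde a})$. Then $\int h=0$, so
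$$\int(a-\tilde a)h=\int h\,(T*h)=-\lim_{g\to\infty}\int h\,(K*h)\le0 .$$
The integrand on the left is positive wherever $a\ne\tilde a$. Hence $a=\tilde a$, and the constants $\alpha$ agree as well. $\Box$
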